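\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\title[Prime orbits of rank-one systems]{Prime orbits of Chacon's automorphism and of bounded rank-one systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every orbit of Chacon's classical subshift is equidistributed along the primes, with an error term which saves any power of the logarithm. More generally, we establish a prime number theorem for every rank-one subshift with bounded parameters. The method also applies to the mixing staircase transformation.
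\end{abstract}

\maketitle

\section{Introduction}

A rank-one construction is specified by cutting parameters $r_j\ge2$ and spacer parameters $s_{j,a}\ge0$, where $j\ge0$ and $0\le a<r_j$. Its towers are coded by the words
$$
B_0:=0,\qquad B_{j+1}:=B_j1^{s_{j,0}}B_j1^{s_{j,1}}\cdots B_j1^{s_{j,r_j-1}},
$$
which converge to a one-sided sequence $B_\infty$. Let $X\subset\{0,1\}^\ZZ$ be the set of sequences whose finite subwords all occur in $B_\infty$, and let $T$ be the shift. We always assume that the parameters grow at most polynomially in $j$. The frequencies of subwords of $B_j$ then converge, and define an invariant probability measure $\mu$. The construction is \emph{bounded} if its parameters are. The best known example is Chacon's automorphism, given by $B_{j+1}=B_jB_j1B_j$. The construction is a \emph{staircase} if $s_{j,a}=a$, and $r_j\ge3$ for large $j$. The staircase with $r_j=j+2$ is mixing, by a theorem of Adams~\cite{Adams}.

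A topological system satisfies a \emph{prime number theorem} if the averages
\begin{equation}
\label{eq:averages}
\frac1{\pi(N)}\sum_{p\le N}f(T^px)
\end{equation}
over the primes converge for every continuous $f$ and \emph{every} point $x$. Convergence almost everywhere always holds (Bourgain~\cite{Bourgain88}, Wierdl~\cite{Wierdl}), but convergence everywhere may fail even under unique ergodicity~\cite{KLR}. It is known for nilsystems (Green and Tao~\cite{GT}), for uniquely ergodic analytic skew products (Kanigowski, Lema\'nczyk and Radziwi\l\l~\cite{KLR}), and for several systems generated by digits (Mauduit and Rivat~\cite{MR}, M\"ullner~\cite{Mullner}, Drmota, M\"ullner and Spiegelhofer~\cite{DMS}).

For bounded rank-one systems, orthogonality to the M\"obius function is due to Bourgain~\cite{Bourgain13} and to El~Abdalaoui, Lema\'nczyk and de~la~Rue~\cite{ALR}. The disjointness arguments used there give no information on primes. Bourgain also obtained a prime number theorem when the words are made of long repetitions, as in $B_{j+1}=B_j^{p_j}1B_j^{q_j}$ with large exponents, or in certain exchanges of three intervals (see also~\cite{FeM}). His proof requires the Fourier transform of the words to have a very small $L^1$ norm. To our knowledge, the problem has remained open for general bounded constructions, and for Chacon's automorphism itself.

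In this paper we solve it for all bounded constructions, and also for staircases. Theorem~\ref{thm:main} provides an explicit integer $d\ge1$ such that, uniformly in $x$, the average~\eqref{eq:averages} behaves like the average over the integers coprime to $d$. One has $d=1$ for totally ergodic constructions, so that every generic point is then generic along the primes. Every bounded rank-one subshift which does not contain the fixed point $1^\infty$ satisfies a prime number theorem. For Chacon's subshift and locally constant $f$, the average~\eqref{eq:averages} is $\int f\,d\mu+O((\log N)^{-A})$ for every $A$.

Our starting point is the work of Janvresse, Prikhod'ko, de~la~Rue and Ryzhikov~\cite{JPRR} on weak limits of powers of Chacon's automorphism. They use its representation by a cocycle $\phi$ over the odometer, and show that each suitable pattern in the digits of $m$ contracts the Fourier transform $\EE[z^{\phi^{(m)}}]$ by a definite factor. In Section~\ref{sec:representation} we set up this representation for a general construction, and measure the contraction available at each stage and each frequency. In Section~\ref{sec:correlations} we extend their estimate from one increment to a cube of increments (Lemma~\ref{lemma:cube}), and we reduce sums over primes to such cubes. The reduction removes windows of digits one after the other. This technique comes from Spiegelhofer~\cite{Spiegelhofer} and from~\cite{DMS}, and goes back to~\cite{MR}; for uniformity norms of digital functions, see also~\cite{FK}. Here the scales of the numeration system are real numbers with no Diophantine property, and we prescribe the digits of the increments. This takes care of the frequencies at which many stages contract. At the other frequencies, the words behave like long repetitions, and the circle method applies (Section~\ref{sec:properties}). A similar alternative, for the whole system rather than for each frequency, appears in~\cite{Bourgain13}. The two estimates are combined in Section~\ref{sec:primes}.

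\section{Representation of rank-one words over an odometer}
\label{sec:representation}

We write $e(t):=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\ZZ$. The letter $p$ denotes a prime, $\Lambda$ is von Mangoldt's function and $\varphi$ is Euler's function. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The cocycle and the polynomials $F_{j,k}$}

Let $h_j$ be the length of $B_j$, and $u_j(a):=ah_j+\sum_{i<a}s_{j,i}$. For $j\le k$, the copies of $B_j$ which make up $B_k$ start at the points of
$$
E_{j,k}:=\Bigl\{\sum_{j\le i<k}u_i(a_i):\ 0\le a_i<r_i\Bigr\}\subset[0,h_k).
$$
These points are $h_j$-separated. We set $E_j:=\bigcup_kE_{j,k}$ and
$$
F_{j,k}(t):=\sum_{u\in E_{j,k}}e(ut)=\prod_{j\le i<k}F_{i,i+1}(t).
$$
The mean distance between consecutive copies of $B_j$ is the real number
$$
H_j:=\lim_{k\to\infty}\frac{h_k}{r_j\cdots r_{k-1}}=h_j+\sum_{k\ge j}\frac{\sum_as_{k,a}}{r_j\cdots r_k}.
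$$
We have $H_{j+1}=r_jH_j$. The difference $H_j-h_j$ grows at most polynomially, and it is bounded for a bounded construction. Since $h_j\ge2^j$, we have $H_j\asymp h_j$.

The \emph{digits} of a real number $z$ are $a_j(z):=\lfloor z/H_j\rfloor\bmod r_j$. We define
$$
G_{j,k}(z):=\sum_{j\le i<k}\bigl(u_i(a_i(z))-a_i(z)H_i\bigr).
$$
This function has period $H_k$ and is constant on each interval $[iH_j,(i+1)H_j)$. It is the centered sum of the spacer cocycle over the odometer: the elements of $E_{j,k}$, in increasing order, are
\begin{equation}
\label{eq:positions}
iH_j+G_{j,k}(iH_j),\qquad 0\le i<H_k/H_j.
\end{equation}
Moreover $\|G_{j,k}\|_\infty\ll k^C$. In particular,
\begin{equation}
\label{eq:counting}
\#\bigl(E_{j,k}\cap[0,z)\bigr)=z/H_j+O(k^C)\qquad(0\le z\le h_k).
\end{equation}

\subsection{Recurrence formulas for the gaps}

Let $\gamma_j(0),\gamma_j(1),\dots$ be the successive differences between the elements of $E_j$. The definition of $B_{j+1}$ gives
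\begin{equation}
\label{eq:gaps}
\begin{aligned}
\gamma_j(r_ji+a)&=h_j+s_{j,a}\qquad(0\le a\le r_j-2),\\
\gamma_j(r_ji+r_j-1)&=\gamma_{j+1}(i)-u_j(r_j-1).
\end{aligned}
\end{equation}
Put $R_j:=r_jr_{j+1}$. The gaps seen inside $B_{j+2}$ are those with $i\le R_j-2$. For each of them, $\gamma_j(i)-h_j$ is a sum of at most two spacer parameters. We define the \emph{activity} of stage $j$ at the frequency $t$ by
$$
\alpha_j(t):=\max_{1\le\ell\le R_j-2}\ \frac1{R_j}\sum_{i=0}^{R_j-2-\ell}\bigl|e(t\gamma_j(i+\ell))-e(t\gamma_j(i))\bigr|^2\in[0,4].
$$
For a bounded construction, the functions $\alpha_j$ have a common Lipschitz constant.

\begin{lemma}
\label{lemma:oscillation}
If $j<k$ and $0\le i\le H_k/H_j-2$, then
$$
\bigl|e(t\gamma_j(i))-e(t\gamma_j(0))\bigr|\le\sum_{j\le l<k}\bigl(R_l\,\alpha_l(t)\bigr)^{1/2}.
$$
\end{lemma}

\begin{proof}
For $i\le R_j-2$, the first term on the right is already an upper bound. By~\eqref{eq:gaps}, the same is true if $i\not\equiv-1\pmod{r_j}$. If $i=r_ji'+r_j-1$, then $\gamma_j(i)-\gamma_j(r_j-1)=\gamma_{j+1}(i')-\gamma_{j+1}(0)$ with $i'\le H_k/H_{j+1}-2$, and we conclude by induction on $k-j$.
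\end{proof}

\begin{lemma}
\label{lemma:period}
For a bounded construction, either $\gcd E_j$ is eventually constant, or $B_\infty$ is periodic.
\end{lemma}

\begin{proof}
Since $E_{j+1}\subset E_j$, the number $\gcd E_j$ divides $\gcd E_{j+1}$. If $\alpha_j\not\equiv0$, two gaps inside $B_{j+2}$ differ, and $\gcd E_j$ is at most twice the largest spacer parameter. If this happens infinitely often, we are in the first case. Otherwise, Lemma~\ref{lemma:oscillation} shows that $\gamma_j$ is constant for large $j$, so $B_\infty$ is periodic.
\end{proof}

We denote by $d$ the eventual value of $\gcd E_j$ when it exists, and the period of $B_\infty$ in the remaining bounded case. For Chacon's automorphism and for staircases, $\gamma_j(1)-\gamma_j(0)=1$ for large $j$, hence $d=1$. In general, the height in tower $k\ge j$, taken modulo $\gcd E_j$, defines a cyclic factor of the cutting-and-stacking transformation. Thus $d=1$ whenever this transformation is totally ergodic.

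\subsection{Active frequencies}

From now on $L$ is a fixed index and $N$ is a large integer. We define $n$ by $h_{n-1}<N\le h_n$, and we abbreviate
$$
E:=E_{L,n},\qquad F:=F_{L,n}.
$$
Then $n\ll\log N$. The quantities $H_n/N$, $r_j$ and $\|G_{j,n}\|_\infty$ $(j\le n)$ are at most $(\log N)^C$. Implied constants may depend on the construction and on $L$.

Let $0<w\le1/900$ be fixed, and $W:=N^w$. We say that $t$ is \emph{$(w,\eta,K)$-active} if there are two indices $b_1,b_2$ with
$$
W^{300}\le H_{b_1},\qquad W^{300}H_{b_1}\le H_{b_2}\le NW^{-300},
$$
such that, for each $b\in\{b_1,b_2\}$, at least $K$ indices $j$ satisfy
$$
H_b/W\le H_j\le H_b\quad\text{and}\quad\alpha_j(t)\ge\eta.
$$
The numbers $\eta$ and $K$ may depend on $N$, but we always require
$$
\eta K\ge(\log N)^{1/10}.
$$
Hence a factor $e^{-c\eta K}$ absorbs any power of $\log N$, after a decrease of $c$. Conversely $\eta K\ll\log W$, so each fixed negative power of $W$ is $O(e^{-c\eta K})$ for some $c>0$.

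\section{Correlations of the cocycle}
\label{sec:correlations}

In this section the construction need not be bounded, and constants may depend on $w$.

\subsection{Decay along cubes}

Fix an integer $\nu\ge2$, and an integer $\sigma$ with $2^\sigma\ge4\nu$. For $j\ge\sigma$, let $\lambda_j$ be the largest multiple of $H_{j-\sigma}$ which does not exceed $H_j/(2\nu)$. Then $\lambda_j\ge H_j/(4\nu)$. Given $t$, let $\ell_j$ realize the maximum in the definition of $\alpha_j(t)$.

\begin{lemma}
\label{lemma:cube}
Let $\JJ\subset[a+\sigma+2,a'-2]$ be a set of indices with mutual distances at least $\sigma+4$. Let $v_\omega$, $\omega\in\{0,1\}^\nu$, be real numbers such that, for all $j\in\JJ$ and all $\omega$,
\begin{equation}
\label{eq:pattern}
\operatorname{dist}\bigl(v_\omega-\omega_1\ell_jH_j-(\omega_2+\dots+\omega_\nu)\lambda_j,\ H_{j+2}\ZZ\bigr)<H_{j-\sigma-2}.
\end{equation}
Set $\Gamma(z):=\sum_\omega(-1)^{\omega_1+\dots+\omega_\nu}G_{a,a'}(z+v_\omega)$. Then
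$$
\Bigl|\frac1{H_{a'}}\int_0^{H_{a'}}e(t\Gamma(z))\,dz\Bigr|\le\prod_{j\in\JJ}\Bigl(1-\frac{\alpha_j(t)}{32\nu}\Bigr).
$$
\end{lemma}

\begin{proof}
Let $z$ be uniform in $[0,H_{a'})$, so that its digits are independent. For $j\in\JJ$ and $0\le i\le R_j-2-\ell_j$, let $A_{j,i}$ be the set defined by
\begin{align*}
z\bmod H_{j+2}&\in\bigl[(i+1)H_j-\nu\lambda_j,\ (i+1)H_j-(\nu-1)\lambda_j\bigr),\\
z\bmod H_{j-\sigma}&\in\bigl[H_{j-\sigma-2},\ H_{j-\sigma}-H_{j-\sigma-2}\bigr).
\end{align*}
For fixed $j$, the sets $A_{j,i}$ and $A_{j,i}+\lambda_j$ are pairwise disjoint. Each has probability at least $1/(8\nu R_j)$, and is determined by the digits of index in $[j-\sigma-2,j+1]$.

Let $z\in A_{j,i}$. By the second condition, adding to $z$ the error allowed in~\eqref{eq:pattern} does not change $\lfloor z/H_{j-\sigma}\rfloor$. We can therefore compare the digits of $z+v_\omega$ with those of $z+\lambda_j+v_\omega$.
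\begin{itemize}
\item The digits of index less than $j-\sigma$, or at least $j+2$, are the same for both numbers.
\item For each of the two numbers, the digits of index in $[j-\sigma,j)$ do not depend on $\omega_1$. Their contributions to $\Gamma$ cancel.
\item The integer $a_j+r_ja_{j+1}$ equals $i+\omega_1\ell_j$ at $z+v_\omega$. It has the same value at $z+\lambda_j+v_\omega$, except when $\omega_2=\dots=\omega_\nu=1$, in which case it is larger by~$1$.
\end{itemize}
By~\eqref{eq:positions}, we get
$$
\Gamma(z+\lambda_j)-\Gamma(z)=(-1)^\nu\bigl(\gamma_j(i+\ell_j)-\gamma_j(i)\bigr).
$$

Let $\iota_j$ be the measure-preserving involution which exchanges each $A_{j,i}$ with $A_{j,i}+\lambda_j$ by translation, and fixes the other points. Then $e(t\Gamma\circ\iota_j)=\zeta_j\,e(t\Gamma)$, where $|\zeta_j|=1$ and $\EE|1-\zeta_j|^2\ge\alpha_j(t)/(4\nu)$. The function $\zeta_j$ depends only on the digits in $[j-\sigma-2,j+1]$, and $\iota_j$ changes no other digit. These blocks of digits are disjoint. Averaging over the group generated by the $\iota_j$, we obtain
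$$
|\EE\,e(t\Gamma)|=\Bigl|\EE\Bigl[e(t\Gamma)\prod_{j\in\JJ}\frac{1+\zeta_j}2\Bigr]\Bigr|\le\prod_{j\in\JJ}\EE\frac{|1+\zeta_j|}2.
$$
It remains to use $|1+\zeta|/2\le1-|1-\zeta|^2/8$ for $|\zeta|=1$.
\end{proof}

\subsection{Increments with prescribed digits}

\begin{lemma}
\label{lemma:shifts}
Let $Z\ge1$ and $\theta,\theta'\in\RR$. Assume that $\|u\theta+u'\theta'\|\ge W^{50}/Z$ for all integers $1\le|u|\le W^6$, $|u'|\le W^6$. Then for every $\beta\in\RR$ there is an integer $\kappa$ with
$$
|\kappa|\le Z/W,\qquad\|\kappa\theta-\beta\|\le W^{-2},\qquad\|\kappa\theta'\|\le W^{-2}.
$$
\end{lemma}

\begin{proof}
Let $\Delta(x):=\max(0,1-W^2\|x\|)$. Its Fourier coefficients are nonnegative with sum $1$. We have $\hat\Delta(0)=W^{-2}$ and $\hat\Delta(u)\le W^2/(\pi u)^2$, so $\sum_{|u|>W^6}\hat\Delta(u)\le W^{-4}/4$. Let $\kappa$ be the difference of two independent uniform variables in $[0,Z/W]\cap\ZZ$. Then $0\le\EE\,e(\kappa\xi)\le(W/(Z\|\xi\|))^2$.

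Expand $\EE[\Delta(\kappa\theta-\beta)\Delta(\kappa\theta')]$ as a sum over $(u,u')$. The terms with $u=0$ are nonnegative, and one of them is $W^{-4}$. The terms with $u\ne0$ have total modulus at most $W^{-4}/2+W^{-98}$. The expectation is therefore positive.
\end{proof}

\begin{lemma}
\label{lemma:count}
Let $M,Y\ge1$ and $\delta,\delta'>0$. Assume that $\|q\xi\|\ge\delta'$ for all integers $1\le q\le Y$. Then, for every $\beta\in\RR$,
$$
\#\{m\in[M,2M):\ \|m\xi+\beta\|<\delta\}\ll1+M/Y+M\delta+Y\delta/\delta'.
$$
\end{lemma}

\begin{proof}
This is clear unless two solutions differ by some $1\le q\le Y$. In that case $\rho:=\|q\xi\|$ lies in $[\delta',2\delta)$. Along a class modulo $q$, the point $m\xi+\beta$ moves on the circle by steps of length $\rho$. It makes $O(1+M\rho/q)$ turns, and each turn contains $O(\delta/\rho)$ solutions. We sum over the $q$ classes.
\end{proof}

The scale $H_b$ may resonate with the lowest scales. The next lemma shows that this cannot happen for both $b_1$ and $b_2$.

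\begin{lemma}
\label{lemma:resonance}
Let $b_1,b_2$ be as in the definition of an active frequency. For at least one $b\in\{b_1,b_2\}$, we have
$$
\Bigl\|\frac u{H_b}+\frac{u'}{H_j}\Bigr\|\ge\frac{W^{150}}N
$$
for all integers $1\le|u|\le W^{19}$, $|u'|\le W^{19}$, and all $j$ with $H_j/H_b\notin(W^{-20},W^{20})$.
\end{lemma}

\begin{proof}
Note that $W^{150}/N\le W^{-150}/H_b$. If $H_j\ge W^{20}$, the modulus of $u/H_b+u'/H_j$ lies between $1/(2H_b)$ and $1/2$, so the inequality holds for both choices of $b$.

Suppose that it fails for $b_1$ and for $b_2$, and let $H$ be the largest scale $H_j<W^{20}$. We get integers $1\le|u_i|\le W^{19}$ and $|v_i|\le W^{39}$ with $\|u_i/H_{b_i}+v_i/H\|<W^{150}/N$. Hence
$$
\frac1{2H_{b_i}}\le\Bigl\|\frac{v_i}H\Bigr\|\le\frac{2W^{19}}{H_{b_i}}\qquad(i=1,2),
$$
and $v_i\ne0$. The numbers $|v_2|\,\|v_1/H\|$ and $|v_1|\,\|v_2/H\|$ are less than $1/2$, so both are equal to $\|v_1v_2/H\|$. This gives $H_{b_2}\le4W^{58}H_{b_1}$, a contradiction.
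\end{proof}

\subsection{The cocycle along the primes}

For $y\in\RR$, let $\BB_y$ be the set of integers $1\le m\le N$ such that $\|(m+y)/H_j\|\le1/W$ for some $j<n$. We call $y$ \emph{regular} if $\#\BB_y\le NW^{-1/2}$. The mean of $\#\BB_y$ over any unit interval is $O(nN/W)$. Hence every unit interval contains a regular point.

\begin{prop}
\label{prop:digital}
Let $t$ be $(w,\eta,K)$-active, let $y$ be regular, and let $H_l\le W$. Then, uniformly in these data, in $\beta\in\RR$ and in $N'\le N$,
$$
\sum_{m\le N'}\Lambda(m)\,e\bigl(tG_{l,n}(m+y)+\beta m\bigr)\ll Ne^{-c\eta K}.
$$
\end{prop}

\begin{proof}
Put $g(m):=e(tG_{l,n}(m+y)+\beta m)$. We apply Vaughan's identity with both cut-offs equal to $N^{1/4}$ (see~\cite[Chapter~24]{Davenport}). In each resulting sum, one variable can be restricted to a dyadic range $[M,2M)$ with $M\le N^{1/2}$. In the bilinear sums we have $M\ge N^{1/4}$, and we apply the Cauchy--Schwarz inequality in the other variable. The coefficients are bounded by $\log N$ times the divisor function. With $Z:=N/M$, it is thus enough to prove the following two statements.
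\begin{itemize}
\item[(I)] If $1\le M\le N^{1/2}$, then for all but $O(MW^{-1/8})$ integers $m\in[M,2M)$ and all intervals $J\subset[1,N/m]$, we have $\sum_{k\in J}g(mk)\ll Ze^{-c\eta K}$.
\item[(II)] If $N^{1/4}\le M\le N^{1/2}$, then for all but $O(M^2W^{-1/8})$ pairs $m,m'\in[M,2M)$ and all intervals $J\subset[1,N/\max(m,m')]$, the same bound holds for $\sum_{k\in J}g(mk)\overline{g(m'k)}$.
\end{itemize}
We prove them together.

\medskip
\emph{Step 1: cutting the digits into windows.}
Let $b$ be given by Lemma~\ref{lemma:resonance}. Let $a$ be the largest index with $H_a\le H_bW^{-20}$, and $a'$ the smallest with $H_{a'}\ge H_bW^{20}$. Then $l\le a<a'\le n$ and $H_{a'}/H_a\le W^{41}$.

For the factor $g(mk)$, we cut $[l,a)$ and $[a',n)$ into windows $[j,j')$ with $H_{j'}/H_j\le W$. In case (II), we cut the whole of $[l,n)$ in this way for the factor $\overline{g(m'k)}$. A greedy choice produces at most $\nu:=\lceil9/w\rceil$ windows in total. The summand becomes $f_0(k)f_1(k)\cdots f_\nu(k)$, where
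$$
f_0(k):=e\bigl(tG_{a,a'}(mk+y)+\beta'k\bigr)
$$
for some real $\beta'$, and where the $i$-th window $[j,j')$ gives
$$
f_i(k):=e\bigl(\pm tG_{j,j'}(m_ik+y)\bigr),\qquad m_i\in\{m,m'\}.
$$
We set $\theta:=m/H_b$ and $\theta_i:=m_i/H_{j'}$. If there are fewer than $\nu$ windows, we complete the list with $f_i:=1$ and $\theta_i:=0$.

\medskip
\emph{Step 2: discarding exceptional multipliers.}
Let $\delta:=W^{50}/Z$. We claim that, outside the exceptional sets allowed in (I) and (II),
\begin{align}
&\|u\theta+u'\theta_i\|\ge\delta&&(1\le|u|\le W^6,\ |u'|\le W^6,\ 1\le i\le\nu),\label{eq:D1}\\
&\|um/H_{a'}\|\ge\delta&&(1\le u\le W^{42}),\label{eq:D2}\\
&\#\{k:\ mk\in\BB_y\}\le ZW^{-1/8}&&\text{(and likewise for $m'$)}.\label{eq:D3}
\end{align}
By the divisor bound, $O(NW^{-1/4})$ pairs $(m,k)$ satisfy $mk\in\BB_y$. This gives~\eqref{eq:D3}.

For the other two conditions we use Lemma~\ref{lemma:count} with $\delta':=W^{150}/N$. For~\eqref{eq:D1} we take $Y:=W^{13}$. If the $i$-th window belongs to $g(mk)$, we take $\xi:=u/H_b+u'/H_{j'}$. Otherwise we take $\xi:=u/H_b$, and $u'\theta_i$ is a constant once $m'$ is fixed. The hypothesis on $\xi$ follows from Lemma~\ref{lemma:resonance}. For~\eqref{eq:D2} we take $Y:=W^{43}$ and $\xi:=u/H_{a'}$; here $\delta'\le q\xi\le1/2$ for $1\le q\le Y$.

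In all cases $M\delta+Y\delta/\delta'\ll M/Y$, so each inequality fails for $O(1+M/Y)$ values of $m$. If $2M\le Y$, we are in case (I), and there is no failure at all because $\|m\xi\|\ge\delta'>\delta$. Summing over $u,u',i$, we discard $O(M/W)$ values of $m$ (for each $m'$ in case (II)). This proves the claim.

\medskip
\emph{Step 3: random increments.}
Let $\sigma,\lambda_j,\ell_j$ be as in Lemma~\ref{lemma:cube}. Since $t$ is active, there is a set $\JJ$ of $\gg K$ indices $j\le b-2$, with mutual distances at least $\sigma+6$, such that $H_j\ge H_b/W$ and $\alpha_j(t)\ge\eta$. For large $N$, it is contained in $[a+\sigma+2,a'-2]$. Let $\epsilon_{i,j}$ $(1\le i\le\nu,\ j\in\JJ)$ be independent and uniform in $\{0,1\}$, and set
$$
z_1:=\sum_{j\in\JJ}\epsilon_{1,j}\ell_jH_j,\qquad z_i:=\sum_{j\in\JJ}\epsilon_{i,j}\lambda_j\quad(2\le i\le\nu).
$$
By~\eqref{eq:D1} and Lemma~\ref{lemma:shifts}, we can choose an integer $\kappa_i$, as a function of $z_i$, with
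$$
|\kappa_i|\le Z/W,\qquad\Bigl\|\frac{m\kappa_i-z_i}{H_b}\Bigr\|\le W^{-2},\qquad\|\kappa_i\theta_i\|\le W^{-2}.
$$
The variables $\kappa_1,\dots,\kappa_\nu$ are independent. Let $\kappa$ be their sum.

If $[j,j')$ is the $i$-th window, then $m_i\kappa_i$ is within $H_j/W$ of $H_{j'}\ZZ$. Hence $f_i(k)=f_i(k-\kappa_i)$ for $k\in J$, unless $m_ik\in\BB_y$. We make these replacements, using~\eqref{eq:D3}, and then translate $k$ by $\kappa$. This gives
$$
\sum_{k\in J}\prod_{i=0}^\nu f_i(k)=\sum_{k\in J}\EE\Bigl[f_0(k+\kappa)\prod_{i=1}^\nu f_i(k+\kappa-\kappa_i)\Bigr]+O(ZW^{-1/8}).
$$
For $i\ge1$, the $i$-th factor in the expectation does not depend on $\kappa_i$. We remove these factors by applying the Cauchy--Schwarz inequality once for each variable $\kappa_i$. Let the superscripts $(0)$ and $(1)$ denote two independent copies of our random variables, and let $\Gamma$ be the function of Lemma~\ref{lemma:cube} associated with
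$$
v_\omega:=m\bigl(\kappa_1^{(\omega_1)}+\dots+\kappa_\nu^{(\omega_\nu)}\bigr).
$$
The linear phase in $f_0$ cancels since $\nu\ge2$. We find that the modulus of the above expectation, raised to the power $2^\nu$, is at most the nonnegative number $\EE\,e(t\Gamma(mk+y))$. By H\"older's inequality, it remains to show that
\begin{equation}
\label{eq:box}
\EE\,\frac1Z\sum_{1\le k\le Z}e\bigl(t\Gamma(mk+y)\bigr)\ll e^{-c\eta K}.
\end{equation}

\medskip
\emph{Step 4: contraction.}
By~\eqref{eq:D2} and the Erd\H{o}s--Tur\'an inequality, the points $km/H_{a'}$, $1\le k\le Z$, have discrepancy $O(W^{-42})$ modulo $1$. The function $\Gamma$ is a step function with $O(W^{41})$ jumps in a period. Up to an error $O(1/W)$, we may therefore replace the average over $k$ in~\eqref{eq:box} by the mean of $e(t\Gamma)$ over a period.

Call $j\in\JJ$ \emph{good} if $\epsilon^{(0)}_{i,j}=0$ and $\epsilon^{(1)}_{i,j}=1$ for all $i$. These events are independent, each of probability $4^{-\nu}$. Condition~\eqref{eq:pattern} holds at every good $j$. Indeed, $H_b$ and the contributions to $v_\omega$ of the indices larger than $j$ are multiples of $H_{j+2}$. The indices smaller than $j$ contribute at most $2H_{j-\sigma-4}\le H_{j-\sigma-2}/2$. The approximation of the $m\kappa_i$ by the $z_i$ costs at most $\nu H_j/W<H_{j-\sigma-2}/2$.

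We apply Lemma~\ref{lemma:cube} to the set of good indices, and take the expectation. The left-hand side of~\eqref{eq:box} is then at most
$$
\Bigl(1-\frac{4^{-\nu}\eta}{32\nu}\Bigr)^{\#\JJ}+O(1/W)\ll e^{-c\eta K}.\qedhere
$$
\end{proof}

\subsection{Contribution of the active frequencies}

For a compactly supported $C^2$ function $\psi$ on $\RR$, we set $\check\psi(z):=\int\psi(t)e(tz)\,dt$ and
$$
f_\psi(z):=\sum_{u\in E}\check\psi(z-u)=\int_\RR\psi(t)\overline{F(t)}e(tz)\,dt.
$$

\begin{prop}
\label{prop:active}
Assume that $0\le\psi\le1$ and $|\psi''|\le D$, with $D\ge1$. Assume that $\psi$ is supported in an interval of length at most $1$, all of whose points are $(w,\eta,K)$-active. Then, uniformly in $y\in\ZZ$,
$$
\sum_{p\le N}f_\psi(p+y)\log p\ll DNe^{-c\eta K}.
$$
\end{prop}

\begin{proof}
Let $c_0\le1/10$ be an admissible constant in Proposition~\ref{prop:digital}. Let $l$ be the largest index such that $H:=H_l\le e^{c_0\eta K/2}$. Then $e^{c_0\eta K/3}\le H\le W$. For large $N$, we have $l\ge L$, and $G:=G_{l,n}$ satisfies $\|G\|_\infty+1\le H^{1/2}/4$. Choose a regular $y'\in[y,y+1]$.

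By~\eqref{eq:positions}, $E$ is the union of the sets
\begin{equation}
\label{eq:groups}
E_{L,l}+iH+G(iH),\qquad0\le i<H_n/H.
\end{equation}
We compare $f_\psi(m+y)$ with the corresponding sum over a periodic set:
\begin{align*}
\tilde f(m)&:=\sum_{i\in\ZZ}\ \sum_{u\in E_{L,l}}\check\psi\bigl(m+y-u-iH-G(m+y')\bigr)\\
&\phantom{:}=\frac1H\sum_{t\in H^{-1}\ZZ}\psi(t)\overline{F_{L,l}(t)}\,e\bigl(t(m+y)-tG(m+y')\bigr),
\end{align*}
by Poisson's formula. Both sets are $1$-separated, and $|\check\psi(z)|\ll D/(1+z^2)$. Hence $f_\psi$ and $\tilde f$ are $O(D)$.

For all but $O(NH^{-1/2})$ integers $1\le m\le N$, the point $m+y'$ is at distance at least $H^{1/2}$ from $H\ZZ$. For such an $m$, and in both sets, only the index $i=\lfloor(m+y')/H\rfloor$ can provide points within $H^{1/2}/2$ of $m+y$. Thus
$$
f_\psi(m+y)=\ind{[0,H_n)}(m+y')\,\tilde f(m)+O(DH^{-1/2}).
$$
The expansion of $\tilde f$ has $O(H)$ terms, with coefficients of modulus at most $1$. We apply Proposition~\ref{prop:digital} to the complex conjugate of each of them. Higher powers of primes being negligible, our sum is $\ll DNH^{-1/2}\log N+HNe^{-c_0\eta K}$.
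\end{proof}

\section{Properties of the polynomials $F_{j,k}$}
\label{sec:properties}

In this section the construction is bounded, and $r:=\max_jr_j$. In particular $h_n\asymp N$ and $n\asymp\log N$.

\subsection{Estimates in $L^1$}

The first lemma is a quantitative form of the argument which proves the singularity of the spectrum (Bourgain~\cite{Bourgain93}, Klemes and Reinhold~\cite{KR}).

\begin{lemma}
\label{lemma:L1}
There is $\delta_0>0$ such that $\|F_{L,k}\|_1\ll h_k^{1/2-\delta_0}$ for all $k\ge L$.
\end{lemma}

\begin{proof}
Let $\Pi_j:=|F_{j,j+1}|/\sqrt{r_j}$, $U_j:=\Pi_j^2-1$ and $V_j(t):=\cos(2\pi u_j(r_j-1)t)$. Since $(1+\Pi_j)^2\le4r_j$ and $(U_j-V_j/r_j)^2\ge0$, we have
$$
\Pi_j=1+\frac{U_j}2-\frac{U_j^2}{2(1+\Pi_j)^2}\le1+\frac{U_j}2-\frac1{8r_j}\Bigl(\frac{2U_jV_j}{r_j}-\frac1{r_j^2}\Bigr).
$$
As $\int U_jV_j=1/r_j$, the right-hand side is a trigonometric polynomial of mean $1-1/(8r_j^3)$. Its nonzero frequencies have modulus in $[h_j,2h_{j+1}]$. When $j$ runs over the multiples of $3$, each $h_j$ exceeds the sum of the preceding numbers $2h_{i+1}$. So the mean of the product of these polynomials is the product of their means.

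Let $\Pi$ be the product of the $\Pi_j$ with $L\le j<k$ and $3\mid j$, and let $\Pi'$ be the product over the other $j\in[L,k)$. We have shown that $\int\Pi\ll e^{-ck}$. By Parseval's identity, $\|\Pi\Pi'\|_2=\|\Pi'\|_2=1$, hence $\int\Pi\,\Pi'^2\le1$. Therefore
$$
h_k^{-1/2}\|F_{L,k}\|_1\le\int\Pi\Pi'\le\Bigl(\int\Pi\Bigr)^{1/2}\Bigl(\int\Pi\,\Pi'^2\Bigr)^{1/2}\ll e^{-ck/2}.
$$
Since $\log h_k\ll k$, the lemma follows.
\end{proof}

The second lemma is a version, localized in frequency, of~\cite[Lemma~4]{Bourgain13}.

\begin{lemma}
\label{lemma:inactive}
For every $\varepsilon>0$, there exist $\eta,\rho>0$ with the following property. If $I$ is an interval of length at most $1$, and if $\sup_I\alpha_j\le2\eta$ for all but at most $\rho n$ indices $j<n$, then $\int_I|F|\ll N^\varepsilon$.
\end{lemma}

\begin{proof}
Let $\mathcal P_j$ be the partition of $\RR$ into the intervals $[i/H_j,(i+1)/H_j)$. These partitions are nested. Set
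$$
Z_j:=\frac1{H_j}\sum_{J\in\mathcal P_j}\ \sup_{J\cap I}|F_{L,j}|,
$$
an empty supremum being $0$. Then $Z_L\le3$ and $\int_I|F|\le Z_n$.

Fix a large integer $k$, and cut $[L,n)$ into blocks $[j,j+k)$ and a shorter remainder. For each block, let $R:=H_{j+k}/H_j\le r^k$. We always have $Z_{j+k}\le RZ_j$.

Suppose that the block contains no exceptional index. By Lemma~\ref{lemma:oscillation}, if $\eta$ is small enough in terms of $k$, then on $I$ the polynomial $F_{j,j+k}$ is within $1$ of the geometric sum $\sum_{0\le i<R}e(i\gamma_j(0)t)$. Hence
$$
|F_{j,j+k}(t)|\le1+\min\bigl(R,\|\gamma_j(0)t\|^{-1}\bigr)\qquad(t\in I).
$$
An interval of $\mathcal P_j$ contains $R$ intervals of $\mathcal P_{j+k}$. Since $\gamma_j(0)\asymp H_j$, the suprema of the right-hand side over these intervals add up to $O(R\log R)$. Thus $Z_{j+k}\le CkZ_j$, with $C$ independent of $k$.

Altogether $Z_n\ll_k(Ck)^{n/k}r^{k\rho n}$. We choose $k$ large, and then $\rho$ small.
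\end{proof}

\subsection{Behavior on the major arcs}

We use the following consequence of Gallagher's prime number theorem (\cite[Theorem~7]{Gallagher}, in the form of~\cite[Lemma~4.3]{MV}). There is an absolute constant $0<\varepsilon_0\le1/10$ such that, with $Q:=N^{\varepsilon_0}$,
\begin{equation}
\label{eq:Gallagher}
\sum_{k\le Q}\ \sum_{\substack{\chi\bmod k\\ \text{primitive}}}\max_J\Bigl|\sum_{p\in J}\chi(p)\log p\Bigr|\ll\frac NQ,
\end{equation}
where $J$ ranges over the subintervals of $[1,N]$ of length at most $N/Q$. (In the cited statement, main terms are subtracted for the trivial character and for a possible exceptional character. Each of them is $O(N/Q)$.)

Let $S(t):=\sum_{Q<p\le N}e(pt)\log p$. For a reduced fraction $\xi=a/q\in\RR/\ZZ$ with $q\le Q$, let $\MM(\xi):=\{t:\|t-\xi\|\le Q/N\}$. These \emph{major arcs} are disjoint.

For a primitive character $\chi$, let $S_\chi(\beta):=\sum_{Q<p\le N}\chi(p)e(p\beta)\log p$, and let $\|S_\chi\|$ be its norm in $L^2[-Q/N,Q/N]$. Gallagher's lemma~\cite[Lemma~1]{Gallagher} states that
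\begin{equation}
\label{eq:Gallagher lemma}
\int_{|\beta|\le1/h}\Bigl|\sum_mc_me(m\beta)\Bigr|^2d\beta\ll h^{-2}\int_\RR\Bigl|\sum_{z<m\le z+h/2}c_m\Bigr|^2dz.
\end{equation}
Hence $\|S_\chi\|$ is at most a constant times $QN^{-1/2}$ times the maximum in~\eqref{eq:Gallagher}, and
\begin{equation}
\label{eq:characters}
\sum_{k\le Q}\ \sum_{\substack{\chi\bmod k\\ \text{primitive}}}\|S_\chi\|\ll N^{1/2}.
\end{equation}
Now expand $e(ap/q)$ in characters modulo $q$. The Gauss sum of a character of conductor $k$ has modulus at most $\sqrt k$, and it vanishes unless $q/k$ is squarefree. Therefore
\begin{equation}
\label{eq:S on arcs}
\|S\|_{L^2(\MM(a/q))}\le\frac1{\varphi(q)}\sum_{\substack{k\mid q\\ q/k\text{ squarefree}}}\sqrt k\sum_{\substack{\chi\bmod k\\ \text{primitive}}}\|S_\chi\|\ll N^{1/2}.
\end{equation}
On the other hand, let $j\ge L$ with $h_j\le N/Q$. We have $F=F_{L,j}F_{j,n}$, and $F_{j,n}$ has $O(N/h_j)$ frequencies, which are $h_j$-separated. By~\eqref{eq:Gallagher lemma} with $h=h_j$,
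\begin{equation}
\label{eq:F on arcs}
\|F\|_{L^2(\MM(\xi))}\ll N^{1/2}h_j^{-1}\sup_{\MM(\xi)}|F_{L,j}|.
\end{equation}
In the next lemma we sum this bound with the help of an $L^1$ norm, as Fouvry and Mauduit did for sums of digits~\cite{FoM}.

\begin{lemma}
\label{lemma:tail}
For $1\le q_0\le Q$,
$$
\sum_{q_0<q\le Q}\ \sum_{(a,q)=1}\int_{\MM(a/q)}|SF|\ll Nq_0^{-\delta_0/2}.
$$
\end{lemma}

\begin{proof}
We apply the Cauchy--Schwarz inequality on each arc, and insert the first bound of~\eqref{eq:S on arcs}. Fix a primitive character $\chi$ modulo $k$. Consider the fractions $\xi=a/q$ with $q=kq'\le Q$ and $Z\le q'<2Z$, where $Z$ is a power of $2$ and $kZ\le Q$. Let $j\ge L$ be minimal with $h_j\ge4kZ^2$. Then $h_j\ll kZ^2\le Q^2$, and our fractions are $1/h_j$-separated.

On an interval of length $2/h_j$, the supremum of $|F_{L,j}|$ is at most its mean plus the integral of $|F'_{L,j}|$. By Bernstein's inequality and Lemma~\ref{lemma:L1},
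$$
h_j^{-1}\sum_\xi\sup_{\MM(\xi)}|F_{L,j}|\ll\|F_{L,j}\|_1+h_j^{-1}\|F'_{L,j}\|_1\ll(kZ^2)^{1/2-\delta_0}.
$$
We use~\eqref{eq:F on arcs} and $\varphi(q)\gg q^{1-\delta_0/2}$. The contribution of $\chi$ and $Z$ is then
$$
\ll\|S_\chi\|\,N^{1/2}\sqrt k\,(kZ)^{-1+\delta_0/2}(kZ^2)^{1/2-\delta_0}\le\|S_\chi\|\,N^{1/2}(kZ)^{-\delta_0/2}.
$$
It remains to sum over $Z>q_0/(2k)$, and then over $\chi$ by~\eqref{eq:characters}.
\end{proof}

\section{Orbits along the primes}
\label{sec:primes}

We can now state and prove our main result. The integer $d$ was defined after Lemma~\ref{lemma:period}.

\begin{theo}
\label{thm:main}
Let $(X,T)$ be the subshift of a bounded rank-one construction, or of a staircase whose cutting parameters grow at most polynomially. For every $f\in C(X)$,
\begin{equation}
\label{eq:main}
\sup_{x\in X}\Biggl|\frac1{\pi(N)}\sum_{p\le N}f(T^px)-\frac d{\varphi(d)N}\sum_{\substack{1\le m\le N\\(m,d)=1}}f(T^mx)\Biggr|\xrightarrow[N\to\infty]{}0.
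\end{equation}
Moreover, the following hold.
\begin{itemize}
\item[(i)] If $d=1$, then $(T^px)_p$ is equidistributed with respect to $\mu$ for every $\mu$-generic point $x$.
\item[(ii)] If the construction is bounded and $1^\infty\notin X$, then the averages~\eqref{eq:averages} converge at every point. If in addition $d=1$, they converge uniformly to $\int f\,d\mu$.
\item[(iii)] For Chacon's subshift, every locally constant $f$ and every $A>0$, we have, uniformly in $x\in X$,
$$
\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\int f\,d\mu+O_{f,A}\bigl((\log N)^{-A}\bigr).
$$
\end{itemize}
\end{theo}

If $\gcd E_j$ is unbounded, then $T^d$ is the identity, and the theorem is the prime number theorem in arithmetic progressions. We exclude this case, and we take $L$ large enough to have $\gcd E_L=d$.

\subsection{Visits to the base of a tower}

\begin{prop}
\label{prop:base}
Under the assumptions of Theorem~\ref{thm:main}, we have, uniformly in $y\in\ZZ$,
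$$
\Sigma(y):=\sum_{p\le N}\Bigl(\ind E-\frac d{H_L}\ind{d\ZZ\cap[0,h_n)}\Bigr)(p+y)\,\log p=o(N).
$$
For Chacon's construction, $\Sigma(y)\ll_AN(\log N)^{-A}$ for every $A>0$.
\end{prop}

\begin{proof}
\emph{Bounded constructions.}
Let $F^*(t):=\frac d{H_L}\sum_{m\in d\ZZ\cap[0,h_n)}e(mt)$. Then
$$
\Sigma(y)=\int_0^1S(t)\,e(yt)\,\overline{(F-F^*)(t)}\,dt+O(Q).
$$
Let $\eta,\rho$ be given by Lemma~\ref{lemma:inactive} for $\varepsilon=\varepsilon_0/4$. Fix a finite smooth partition of unity $(\psi_i)$ of $\RR/\ZZ$, independent of $N$, such that each $\psi_i$ is supported in a short closed interval $I_i$ on which every $\alpha_j$ oscillates by at most $\eta$. Call $I_i$ \emph{active} if $\min_{I_i}\alpha_j\ge\eta$ for at least $\rho n$ indices $j<n$. Let $\Psi$ be the sum of the $\psi_i$ over the other intervals. These satisfy the hypothesis of Lemma~\ref{lemma:inactive}, so
\begin{equation}
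\label{eq:Psi}
\int_0^1|F|\Psi\ll Q^{1/4}.
\end{equation}

We check that the points of an active interval are $(w,\eta,K)$-active, with $w$ fixed and $K\gg\log N$. Choose $w$ so small that any range $[Z,ZW^{300}]$ contains at most $\rho n/10$ of the scales $H_j$. Among the indices which make the interval active, discard those with $H_j\notin[W^{300},NW^{-300}]$. The remaining ones can be split into three consecutive groups of at least $\rho n/5$ indices. Because of the middle group, the scales of the first and last groups are separated by a factor at least $W^{300}$. In each of these two groups, $\gg n$ scales lie in a single range $[Z,ZW]$, by the pigeonhole principle. We take for $H_{b_1}$ and $H_{b_2}$ the largest of these scales. Proposition~\ref{prop:active} now gives
$$
\int_0^1S(t)\,e(yt)\,\overline{F(t)}\,(1-\Psi(t))\,dt\ll N^{1-c}.
$$

Outside the major arcs, Dirichlet's approximation theorem and Vinogradov's estimate~\cite[Chapter~25]{Davenport} give $|S|\ll NQ^{-1/2}(\log N)^4$. By~\eqref{eq:Psi}, the integral of $|SF|\Psi$ over this set is $O(N^{1-c})$.

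Let $\MM_d$ be the union of the arcs $\MM(a/q)$ with $q\mid d$. For $j\ge L$, the function $\alpha_j$ vanishes on $d^{-1}\ZZ$. Hence, for large $N$, no active interval meets $d^{-1}\ZZ$, and $\Psi=1$ on $\MM_d$. Both $F$ and $F^*$ have period $1/d$. By~\eqref{eq:counting} and partial summation, $|F-F^*|\ll Qn^C$ on $\MM_d$, so that
$$
\int_{\MM_d}|S|\,|F-F^*|\ll Q^2n^C.
$$
Outside $\MM_d$, we use $|F^*(t)|\ll\|dt\|^{-1}$ and $\|S\|_2^2\ll N\log N$. The integral of $|SF^*|$ over this set is thus $\ll N(Q^{-1}\log N)^{1/2}$.

Together with Lemma~\ref{lemma:tail}, these estimates give, for $1\le q_0\le Q$,
\begin{equation}
\label{eq:small q}
\Sigma(y)\ll N^{1-c}+Nq_0^{-\delta_0/2}+\sum_{\substack{q\le q_0\\ q\nmid d}}\ \sum_{(a,q)=1}\int_{\MM(a/q)}|SF|.
\end{equation}
Let $j_0$ be the largest index with $h_{j_0}\le N^{1/2}$. By~\eqref{eq:S on arcs}, \eqref{eq:F on arcs} and $|F'_{L,j_0}|\le2\pi h_{j_0}^2$,
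\begin{equation}
\label{eq:one arc}
\int_{\MM(\xi)}|SF|\ll N\prod_{L\le j<j_0}\frac{|F_{j,j+1}(\xi)|}{r_j}+QN^{1/2}.
\end{equation}
Let $\xi=a/q$ with $q\nmid d$. Since $\gcd E_j=d$ for all $j\ge L$, infinitely many of the sets $E_{j,j+1}$ are not contained in $q\ZZ$. As they contain $0$, the corresponding factors are at most $1-c(q)$, with $c(q)>0$. So the product tends to $0$. We let $N\to\infty$ and then $q_0\to\infty$ in~\eqref{eq:small q}.

\medskip
\emph{Chacon's construction.}
Here $d=1$, and we take $q_0:=(\log N)^{2A/\delta_0}$. It suffices to show that each arc in~\eqref{eq:small q} contributes $O(N(\log N)^{-A'})$, for every $A'$.

Suppose that $q$ is not squarefree. Then only characters of conductor $1<k\le q_0$ occur in~\eqref{eq:S on arcs}. The Siegel--Walfisz theorem holds in intervals of length $N/Q\ge N^{9/10}$ (see~\cite{PPS}): for these characters, the maximum in~\eqref{eq:Gallagher} is $O(NQ^{-1}(\log N)^{-A'})$ for every $A'$. Hence $\|S\|_{L^2(\MM(a/q))}\ll N^{1/2}(\log N)^{-A'}$ for every $A'$, and we conclude with $\|F\|_2\ll N^{1/2}$.

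Suppose now that $q>1$ is squarefree. We have $E_{j,j+1}=\{0,h_j,2h_j+1\}$, with $h_{j+1}=3h_j+1$ and $2h_j+1=3^{j+1}$. Consider a run of $k+1$ consecutive indices $j$ on which $\|h_j\xi\|$ and $\|(2h_j+1)\xi\|$ are less than $1/100$. We can then represent $\xi$ by a real number with $|\xi|<3/100$, so $q>3$. We represent $h_j\xi$ by $x_j$, with $|x_j|<1/100$. Along the run $x_{j+1}=3x_j+\xi$, so $2x_j+\xi$ is multiplied by $3$ at each step. This number belongs to $q^{-1}\ZZ$. It is nonzero, because it is congruent to $3^{j+1}\xi$ and $q$ is not a power of $3$. Hence $3^k\le q$.

Consequently, $\gg\log N/\log q$ factors in~\eqref{eq:one arc} are smaller than an absolute constant less than $1$. The product is $O(\exp(-c\log N/\log\log N))$, which is enough.

\medskip
\emph{Staircases.}
Again $d=1$. By~\eqref{eq:gaps}, $\gamma_j(i+1)-\gamma_j(i)=1$ whenever $i\bmod r_j\le r_j-3$. Hence, for large $j$,
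$$
\alpha_j(t)\ge\frac{r_j-2}{r_j}\,|1-e(t)|^2\ge\|t\|^2.
$$
Let $t_0:=(\log N)^{-1/3}$. Take $w:=1/1000$, and let $H_{b_1}$ and $H_{b_2}$ be the first scales larger than $N^{1/3}$ and $N^{2/3}$. We see that every $t\in[t_0,1-t_0]$ is $(w,t_0^2,K)$-active, with $K\gg\log N/\log\log N$.

Fix a smooth $\psi_*:\RR\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\psi_0(t):=\psi_*(t/t_0)$. Let $\psi_1(t):=1-\psi_0(t)-\psi_0(t-1)$ on $[0,1]$, and $\psi_1:=0$ elsewhere. On the integers, $\ind E=f_{\psi_0}+f_{\psi_1}$. By Proposition~\ref{prop:active} with $D\ll t_0^{-2}$, the contribution of $f_{\psi_1}$ to $\Sigma(y)$ is $o(N)$.

The function $f_{\psi_0}$ is a smooth average of $\ind E$ at scale $1/t_0$, since $\check\psi_0(z)=t_0\check\psi_*(t_0z)$. In particular it is $O(1)$. Let $l$ be minimal with $H:=H_l\ge(\log N)^{C'}$, where $C'\ge4$ is so large that $\|G_{l,n}\|_\infty+1\le H^{1/2}/4$. Then $l\ll\log\log N$, so $\|G_{L,l}\|_\infty=o(1/t_0)$.

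For all but $O(N/\log^2N)$ integers $1\le m\le N$, the point $m+y$ is at distance at least $H^{1/2}$ from $H\ZZ$. If such a point lies outside $[0,H_n)$, then $f_{\psi_0}(m+y)=o(1)$, because $t_0H^{1/2}\to\infty$. If it lies inside, then up to $o(1)$ a single one of the sets~\eqref{eq:groups} contributes. By~\eqref{eq:positions}, this set is obtained from an arithmetic progression of step $H_L$ by moving each point by $o(1/t_0)$. The progression extends at least $H^{1/2}/2$ on both sides of $m+y$. For some real $z$, Poisson's formula then gives
$$
f_{\psi_0}(m+y)=\sum_{i\in\ZZ}\check\psi_0(z-iH_L)+o(1)=\frac1{H_L}+o(1).
$$
Since $H_n-h_n\le(\log N)^C$, we obtain $\Sigma(y)=o(N)$.
\end{proof}

\subsection{From towers to continuous functions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varrho(m):=\frac d{\varphi(d)}\ind{(m,d)=1}$. We compare the sums
\begin{equation}
\label{eq:two sums}
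\sum_{p\le N}\ind E(p+y)\log p\qquad\text{and}\qquad\sum_{1\le m\le N}\ind E(m+y)\varrho(m).
\end{equation}
Uniformly in $y$, both are equal to
$$
\frac{\varrho(y)}{H_L}\,\#\{1\le m\le N:\ 0\le m+y<h_n\}+o(N).
$$
For the first sum, this follows from Proposition~\ref{prop:base} and the prime number theorem modulo $d$. For the second, it follows from~\eqref{eq:counting} and $E\subset d\ZZ$. Now $E_L=E+E_n$, and an interval of $N$ integers meets at most two of these translates of $E$. Hence, if we replace $E$ by $E_L$ in~\eqref{eq:two sums}, the two sums still differ by $o(N)$, and each is at most $(2d/H_L+o(1))N$.

Let $f(x):=\ind{x_0\cdots x_{k-1}=V}$, where $V$ is a word containing a $0$. These functions, their shifts and the constants span the locally constant functions. Since our estimates are uniform in $x$, it is enough to consider such an $f$. Take $L$ with $h_L\ge k$. Let $\mathcal O$ be the set of positions of $V$ in $B_L$, and let $\mathcal O'$ be the set of integers in $(-k,0)\cup(h_L-k,h_L)$.

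Given $x\in X$, there is $y\ge-1$ such that $x_m=B_\infty(m+y)$ for $1\le m\le N+k$. An occurrence of $V$ in $B_\infty$ either lies inside a copy of $B_L$, or overlaps one of its ends. Thus, for $1\le m\le N$,
\begin{equation}
\label{eq:cylinder}
0\le f(T^mx)-\sum_{v\in\mathcal O}\ind{E_L}(m+y-v)\le\sum_{v\in\mathcal O'}\ind{E_L}(m+y-v).
\end{equation}
As $\#\mathcal O'\le2k$, we get
$$
\limsup_{N\to\infty}\ \sup_{x\in X}\frac1N\Bigl|\sum_{p\le N}f(T^px)\log p-\sum_{1\le m\le N}f(T^mx)\varrho(m)\Bigr|\le\frac{8kd}{H_L}.
$$
We let $L\to\infty$, and remove the weights by $\sum_{p\le N}\log(N/p)=o(N)$. This proves~\eqref{eq:main}, and (i) follows.

\medskip
Under the assumptions of (ii), the runs of $1$'s in $B_\infty$ are bounded. So $\gamma_L(i)=h_L+O(1)$, and any interval of length $N$ in $[0,\infty)$ contains $N/h_L+O(1+N/h_L^2)$ points of $E_L$. Here the constants do not depend on $L$. Fix $x$. An integer $y$ which is suitable for $N$ is also suitable for all smaller values, so we can choose $y=y(N)$ in a fixed class modulo $d$. By~\eqref{eq:cylinder},
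$$
\frac1N\sum_{1\le m\le N}f(T^mx)\varrho(m)=\frac1{h_L}\sum_{v\in\mathcal O}\varrho(v-y)+O\Bigl(\frac1{h_L}+\frac{h_L}N\Bigr).
$$
The main term does not depend on $N$. Since $L$ is arbitrarily large, the left-hand side converges. If $d=1$, the main term is $\#\mathcal O/h_L$, which does not depend on $x$ and tends to $\int f\,d\mu$ as $L\to\infty$. This proves (ii).

\medskip
Finally, consider Chacon's subshift. Consecutive copies of $B_n$ are separated by at most one spacer. Hence Proposition~\ref{prop:base} gives, uniformly in $y\ge-h_L-1$,
\begin{equation}
\label{eq:Chacon}
\sum_{p\le N}\Bigl(\ind{E_L}(p+y)-\frac1{H_L}\Bigr)\log p\ll_AN(\log N)^{-A}.
\end{equation}
Let $Y$ be the set of positions in $B_\infty$ of the spacers which lie between copies of $B_L$. For $z\ge0$, we have $\ind Y(z)=1-\sum_{0\le v<h_L}\ind{E_L}(z-v)$. Either $z\in Y$, or $z$ is at position $v$ in a copy of $B_L$ which is followed by a spacer, or $z$ is at position $v$ in a copy which is not. The indicator functions of these cases are
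$$
\ind Y(z),\qquad\ind Y(z-v+h_L),\qquad\ind{E_L}(z-v)-\ind Y(z-v+h_L).
$$
Each case determines the word of length $k\le h_L$ read at $z$. So the indicator function of the occurrences of $V$ is, on $z\ge0$, of the form $c'+\sum_{|v|\le h_L}c_v\ind{E_L}(z+v)$. Its mean value is $\int f\,d\mu=c'+\sum_vc_v/H_L$. By~\eqref{eq:Chacon},
$$
\sum_{p\le N}\Bigl(f(T^px)-\int f\,d\mu\Bigr)\log p\ll_{f,A}N(\log N)^{-A}
$$
uniformly in $x$, and (iii) follows by partial summation.
\end{proof}

\end{document}
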